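\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ms}{\mathbb{S}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hS}{\widehat\Sigma}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}
\title[Four-manifolds with finite total Q-curvature]{Volume growth and curvature integrals on four-manifolds with finite total Q-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
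We prove that every complete four-manifold with non-negative scalar curvature satisfies
$$r^{-4}\Vol B(x,r)+r^{-1}\int_{B(x,r)}|\Ric|^{3/2}\leq C\Big(1+\int_M Q^-\Big)$$
with a universal constant $C$. Nothing is assumed about the Weyl tensor, the topology or the Sobolev constant. If $Q^-$ is integrable and the scalar curvature is non-negative near infinity, we obtain at most Euclidean volume growth and Yau's estimate for the scalar curvature integral. The same proof bounds the volume ratios of an arbitrary complete four-manifold by the $L^2$ norm of its Ricci curvature.
\end{abstract}
\maketitle

\section{Introduction}

On a complete surface, the integral of the negative part $K_g^-$ of the Gaussian curvature controls both the topology and the metric. The topological statement is due to Cohn-Vossen \cite{CV} and Huber \cite{Hu}. The metric statement, due to Fiala \cite{Fi} and Hartman \cite{Ha}, is that every geodesic ball satisfies
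\begin{equation}\label{FH}
\mathrm{Area}\,B^g(x,r)\leq\Big(\pi+\frac12\int_MK_g^-\ud v_g\Big)r^2 .
\end{equation}

In search of a higher-dimensional Cohn-Vossen inequality, Yau (see \cite{SY}) asked whether the scalar curvature $R_g$ of a complete $n$-manifold with $\Ric_g\geq0$ satisfies
\begin{equation}\label{Yau}
\limsup_{r\to\infty}r^{2-n}\int_{B^g(x,r)}R_g\ud v_g<+\infty .
\end{equation}
This is true for non-negative sectional curvature by Petrunin \cite{Pe}, and for locally conformally flat manifolds by Ma \cite{Ma}. In general it is false, as Hao-Zhu \cite{HZ}, Xu \cite{Xu} and Cheng \cite{Ch} have recently shown.

In dimension four, another candidate for the role of the Gaussian curvature is Branson's Q-curvature
$$Q_g=-\frac16\big(\Delta_gR_g-R_g^2+3|\Ric_g|^2\big).$$
Its study on open manifolds was begun by Chang, Qing and Yang \cite{CQY}, \cite{CQY2}. Li \cite{Li24} found that the scalar curvature also governs the lower bound of the Q-curvature integral and the growth of volume. In dimension four, these results read as follows. Here ``near infinity'' means outside a compact set.

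\begin{theorem}[See \cite{CQY}, \cite{Li24}]\label{thm:known}
Let $g=e^{2u}|dx|^2$ be a complete metric on $\mr^4$ with integrable Q-curvature and with $R_g\geq0$ near infinity. Then $0\leq\int Q_g\ud v_g\leq8\pi^2$. If $R_g\geq c|x|^{-\alpha}$ near infinity for some $c>0$ and $\alpha\geq 0$, then
$$\limsup_{r\to\infty}\frac{\log\Vol_g\{|x|<r\}}{\log r^4}\leq\min\Big\{1,\frac\alpha2\Big\}.$$
\end{theorem}

The proofs represent $u$ as a logarithmic potential, and so they depend on conformal flatness. Without it, Gursky \cite{Gu} bounded the Q-curvature integral of closed four-manifolds with $R_g\geq0$, and Jiang-Li-Wang \cite{JLW} proved a Bonnet-Myers theorem. For open manifolds with $R_g\geq0$ and $Q_g\geq0$ which are not Ricci-flat, Li \cite{Li26} recently proved that $\pi_1(M)$ is finite and $|\pi_1(M)|\int Q_g\ud v_g\leq8\pi^2$.

This leaves the metric side of the theory. Do \eqref{FH} and \eqref{Yau} have counterparts for the Q-curvature on a general four-manifold? Our main result gives both.

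\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. If $(M,g)$ is a complete four-manifold with $R_g\geq0$, then for all $x_0\in M$ and $r>0$,
$$\frac{\Vol_gB^g(x_0,r)}{r^4}+\frac1r\int_{B^g(x_0,r)}|\Ric_g|^{3/2}\ud v_g\leq C\Big(1+\int_MQ_g^-\ud v_g\Big).$$
\end{theorem}

The manifold may be collapsed or have infinite topological type, and its Weyl tensor is unrestricted. As far as we know, both bounds are new even when $Q_g\geq0$. If the sign of $R_g$ is prescribed only near infinity, as in Theorem \ref{thm:known}, we obtain the following.

\begin{theorem}\label{thm:infinity}
Let $(M,g)$ be a complete four-manifold with $Q_g^-\in L^1(M)$ and $R_g\geq0$ near infinity.
\begin{enumerate}
\item There is a constant $C_g$ such that, for all $x_0\in M$ and $r>0$,
$$\Vol_gB^g(x_0,r)\leq C_gr^4,\qquad\int_{B^g(x_0,r)}|\Ric_g|\ud v_g\leq C_gr^2 .$$
In particular, Yau's estimate \eqref{Yau} holds.
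\item If $R_g\geq c\,d_g(x_0,\cdot)^{-\alpha}$ near infinity for some $c>0$ and $0\leq\alpha<2$, then
$$\Vol_gB^g(x_0,r)=O\big(r^{1+\frac32\alpha}\big)\quad\text{as }r\to\infty .$$
In particular, the volume grows at most linearly if $R_g\geq c>0$ near infinity.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not determine the best constant $C$, but the form of these estimates is optimal.
\begin{enumerate}
\item The cylinder $\mr\times\ms^3$ has $Q_g=0$ and $R_g>0$. On it, the scale-invariant quantity $r^{2p-4}\int_{B^g(x_0,r)}|\Ric_g|^p$ is unbounded for every $p>3/2$.
\item The scalar-flat metric $(1+\sum_{i=1}^k|x-x_i|^{-2})^2|dx|^2$ has $k+1$ Euclidean ends and $\int Q_g^-=16\pi^2k$. So the linear dependence on $\int Q_g^-$ cannot be improved.
\item Hyperbolic space has $Q_g=6$, and $\mathbb H^2\times\ms^2$ has $R_g=0$. Both have exponential growth, so neither curvature can be left out.
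\item An end $dt^2+t^\alpha g_{\ms^3}$ has integrable Q-curvature and realizes the exponent $1+\frac32\alpha$.
\end{enumerate}
\end{remark}

For a scalar-flat metric one has $Q_g=-\frac12|\Ric_g|^2$. In terms of the Ricci tensor, the volume bound needs no sign condition.

\begin{theorem}\label{thm:L2}
There is a universal constant $C$ such that every geodesic ball in a complete four-manifold satisfies
$$\Vol_gB^g(x_0,r)\leq Cr^4\Big(1+\int_M|\Ric_g|^2\ud v_g\Big).$$
\end{theorem}

The volume estimates of Gallot \cite{Ga} and Petersen-Wei \cite{PW} use only the negative part of the Ricci curvature, but they require an exponent strictly larger than $n/2$. At the critical exponent, Euclidean volume growth has been obtained under additional hypotheses, such as a Sobolev inequality or conformal flatness. See Tian-Viaclovsky \cite{TV} and Carron \cite{Ca1}, \cite{Ca2}.

All three theorems follow from one statement. Write $J=R_g/6$, and let $A=\frac12(\Ric_g-Jg)$ be the Schouten tensor. For a smooth function $H$, set
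$$Q_H:=-\Delta_gH+2J^2-2|A|^2,$$
so that $Q_J=Q_g$.

\begin{theorem}\label{thm:general}
Let $(M,g)$ be a complete four-manifold and let $H\geq0$ be a smooth function with
$$\Lambda:=1+\int_M\big((J-H)^2+Q_H^-\big)\ud v_g<+\infty .$$
Then, for a universal constant $C$ and all $x_0\in M$ and $r>0$,
$$\int_{B^g(x_0,r)}\big(r^{-3}+|\Ric_g|^{3/2}\big)\ud v_g\leq C\Lambda r .$$
\end{theorem}

The idea is to find a conformal metric which looks like a union of cylindrical necks, apart from a set of volume $O(\Lambda)$. The cross-sections of the necks have bounded diameter and total area $O(\Lambda)$. A curve can advance along a neck only by passing through all the cross-sections on its way, and this gives the factor $r$.

The paper is organized as follows. Section \ref{sec:local} collects local estimates for metrics whose Ricci curvature is small in $L^2$. It uses the time change of Sturm \cite{St} in the manner of Carron-Mondello-Tewodrose \cite{CMT}, and an induction on scales of the kind used in \cite{Ca1}. In Section \ref{sec:green} we pass to a conformal metric with square integrable Ricci curvature. This step rests on the Green function identity of Hang-Yang \cite{HY}, and a closely related weighted version of it appears in \cite{Li26}. In Section \ref{sec:scale} we study the regularity scale of this metric. In Section \ref{sec:cylinder} we construct the almost cylindrical metric by solving a quasilinear equation. The identities used there are related to Colding's monotonicity formulas \cite{Co}. In Section \ref{sec:necks} we describe the necks and prove the theorems.

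All manifolds are smooth, connected and without boundary. We write $a\lesssim b$ if $a\leq Cb$, where $C$ is universal unless a dependence is stated, and $a\approx b$ if $a\lesssim b\lesssim a$. A cutoff is a compactly supported Lipschitz function with values in $[0,1]$.

\section{Some estimates for metrics with small Ricci curvature}\label{sec:local}

In this section $X$ is a Riemannian four-manifold, possibly incomplete. We write $|E|$ for the volume of $E$ and $\phi_E=\fint_E\phi$ for the average of $\phi$. A ball $B(x,n)$ is called \emph{$D$-controlled} if $\bar B(x,n+1)$ is compact and different from $X$, and if
\begin{align}
|B(y,t)|&\leq D(t/s)^{9/2}|B(y,s)|,\label{doubling}\\
\fint_{B(y,s/4)}|\phi-\phi_{B(y,s/4)}|&\leq Ds\Big(\fint_{B(y,s)}|\nabla\phi|^{3/2}\Big)^{2/3}\label{poincare}
\end{align}
for all $y\in B(x,n)$, $0<s\leq t\leq1$ and Lipschitz functions $\phi$.

We use the following standard consequences; see \cite{HK}, \cite{BB}, \cite{SC}. Suppose that $B(x,2n)$ is $D$-controlled, $n\geq10$, and let $B=B(y,s)$ with $d(x,y)+s\leq\frac32n$. The constants depend on $D$ and $n$.
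\begin{itemize}
\item[(F1)] The inequality \eqref{poincare} holds with $B$ on both sides, and
$$\Big(\fint_B|\phi-\phi_B|^{18/5}\Big)^{5/18}\lesssim s\Big(\fint_B|\nabla\phi|^2\Big)^{1/2}.$$
The maximal theorem and the John-Nirenberg inequality hold.
\item[(F2)] Let $w>0$ on $B$ and let $b,\tau>0$, on which the constants may also depend. If $\Delta w\geq-bs^{-2}w$, then $\sup_{B/2}w\lesssim(\fint_Bw^\tau)^{1/\tau}$. If $\Delta w\leq bs^{-2}w$, then $\fint_{B/2}w\lesssim\inf_{B/2}w$. If both hold, then $w/w(y)$ satisfies a scale-invariant H\"older estimate on $B/2$.
\item[(F3)] If $-\Delta w=G\geq0$ in $B(x,n)$ with zero boundary values, and $G$ is extended by zero, then
$$w(y)\lesssim\fint_{B(x,n)}G+\int_0^1s\Big(\fint_{B(y,s)}G\Big)\ud s .$$
\end{itemize}
The last fact comes from the Gaussian upper bound for the Dirichlet heat kernel. The first Dirichlet eigenvalue is bounded below by (F1), since $B(x,\frac32n)\setminus B(x,n)$ contains a unit ball.

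The first lemma absorbs a small potential into a weight that hardly changes volumes or distances.

\begin{lemma}\label{lem:weight}
Given $D$, $n\geq10$ and $0<\delta\leq\frac13$, there is $\eps>0$ with the following property. Suppose that $B(x,4n)$ is $D$-controlled, that $V\geq0$ is continuous, and that $s^4\fint_{B(y,s)}V^2\leq\eps$ for all $y\in B(x,4n)$ and $s\leq1$. Then there is a smooth $f\geq0$ on $B(x,n)$ such that
$$-\Delta f\geq\frac{V+|\nabla f|^2}{\delta},\qquad\int_{B(x,n)}(e^{3f}-1)\leq\delta|B(x,1)|,\qquad\int_\gamma(e^f-1)\leq\delta$$
for every minimizing geodesic $\gamma\subset B(x,n)$.
\end{lemma}

\begin{proof}
We use arguments of Coifman-Rochberg \cite{CR} and Hedberg \cite{He}. Constants depend on $D$ and $n$. Set $V_1=V/\sqrt\eps$ and
$$\mathfrak m(y)=1+\sup_{s\leq1}\Big(\fint_{B(y,s)}V_1^{3/2}\Big)^{2/3}.$$
This function is continuous and $\mathfrak m\geq V_1$. Let $y\in B(x,3n)$ and $s\leq1$. At a point of $B(y,s)$, the radii larger than $s$ contribute at most $C\min\{\mathfrak m(y),s^{-2}\}$ to $\mathfrak m$. The smaller radii see only the restriction of $V_1$ to $B(y,2s)$. The weak $L^1$ and strong $L^{4/3}$ maximal inequalities therefore give
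\begin{equation}\label{maximal}
\fint_{B(y,s)}\mathfrak m^{11/10}\lesssim\min\{\mathfrak m(y),s^{-2}\}^{11/10},\qquad\fint_{B(y,s)}\mathfrak m^2\lesssim s^{-4}.
\end{equation}

Choose a smooth $G$ with $\mathfrak m^{11/10}\leq G\leq2\mathfrak m^{11/10}$, and solve $-\Delta w_0=G$ in $B(x,2n)$ with zero boundary values. By (F3) and \eqref{maximal}, we have $w_0\lesssim\mathfrak m^{1/10}$ on $B(x,n)$. Hence $\int_{B(x,n)}w_0\lesssim|B(x,1)|$.

A minimizing geodesic meets a ball of radius $s$ in a set of length at most $2s$. By Fubini's theorem and \eqref{doubling},
$$\int_\gamma\fint_{B(\cdot,s)}\mathfrak m^2\lesssim s\cdot s^{-9/2},\qquad\text{so}\qquad\int_\gamma\fint_{B(\cdot,s)}G\lesssim s^{-77/40}.$$
Since $77/40<2$, (F3) yields $\int_\gamma w_0\lesssim1$.

For small $\eps$, the function $w=1+\eps^{1/4}w_0$ satisfies $w\leq2\mathfrak m^{1/10}$, and thus $-\Delta w\geq\frac12\eps^{-1/4}Vw\geq\delta^{-2}Vw$. Take $f=\delta\log w$ and note that $e^{3f}\leq w$.
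\end{proof}

\begin{prop}\label{prop:regular}
There are universal constants $\eps_0>0$ and $D_0$ with the following property. Suppose that $\bar B(x,r)$ is compact and different from $X$, and that
$$s^4\fint_{B(y,s)}|\Ric|^2\leq\eps_0\quad\text{whenever }d(x,y)+s\leq r .$$
Then \eqref{doubling} and \eqref{poincare} hold with $D=D_0$ whenever $s\leq t$ and $d(x,y)+100t\leq r$.
\end{prop}

\begin{proof}
It suffices to prove that each ball $B(y,s)$ with $d(x,y)+100s\leq r$ satisfies $|B(y,s)|\leq2^{9/2}|B(y,s/2)|$ and \eqref{poincare}, with a large constant $D_0\geq2^{9/2}$. By compactness this is true for all sufficiently small $s$.

Suppose it fails somewhere. Choose a failing ball $B(y,s)$ whose radius is less than twice the infimum of the failing radii, and rescale so that $s=2$. Then $B(y,80)$ is $D_0$-controlled. Let $f$ be given by Lemma \ref{lem:weight} with $n=20$, $V=|\Ric|$ and $\delta=1/100$. This is possible if $\eps_0$ is small in terms of $D_0$.

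Consider the metric $\tilde g=e^{2f}g$ with the measure $\tilde m=e^{2f}dv$. By the conformal change formulas, its Bakry-\'Emery tensor of dimension $N=17/4$ is
$$\Ric-(\Delta f)g-\Big(2+\frac4{N-4}\Big)df\otimes df=\Ric-(\Delta f)g-18\,df\otimes df\geq0 .$$
Write $B_t$ and $\tilde B_t$ for the balls of $g$ and $\tilde g$ centered at $y$. Lemma \ref{lem:weight} gives $B_{t-\delta}\subset\tilde B_t\subset B_t$ for $t\leq10$. The weighted Bishop-Gromov inequality \cite{Qi} now shows
$$|B_2|\leq\tilde m(\tilde B_{2+\delta})\leq(2+\delta)^{N}\tilde m(\tilde B_1)\leq(2+\delta)^{N}(1+\delta)|B_1|\leq2^{9/2}|B_1| .$$
The local $L^1$ Poincar\'e inequality for non-negative Bakry-\'Emery curvature \cite{vR} gives, for some number $c$,
$$\int_{B_{1/2}}|\phi-c|\leq\int_{\tilde B_1}|\phi-c|\ud\tilde m\leq C\int_{B_2}|\nabla\phi|e^f\leq C\Big(\int_{B_2}|\nabla\phi|^{3/2}\Big)^{2/3}(2|B_2|)^{1/3}.$$
Here $C$ does not depend on $D_0$, and $|B_2|\leq2^9|B_{1/2}|$. So \eqref{poincare} holds for our ball if $D_0$ was chosen large. This is a contradiction.
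\end{proof}

\begin{lemma}\label{lem:hessian}
Suppose that $B=B(y,2s)$ is relatively compact and $s^4\fint_B|\Ric|^2\leq1$. If $|\phi|+s^2|\Delta\phi|\leq1$ on $B$, then
$$s^4\int_{B(y,s)}\big(|\nabla^2\phi|^2+|\nabla\phi|^4\big)\lesssim|B| .$$
\end{lemma}

\begin{proof}
Let $s=1$, and take a cutoff $\chi$ in $B$ with $\chi=1$ on $B(y,1)$ and $|\nabla\chi|\leq2$. Put $I_1=\int\chi^4|\nabla\phi|^4$ and $I_2=\int\chi^4|\nabla^2\phi|^2$. From $I_1=-\int\phi\Div(\chi^4|\nabla\phi|^2\nabla\phi)$ we get $I_1\lesssim I_2+|B|$. Caccioppoli's inequality gives $\int\chi^2|\nabla\phi|^2\lesssim|B|$, and then Bochner's formula gives $I_2\lesssim|B|+|B|^{1/2}I_1^{1/2}$. The lemma follows.
\end{proof}

\section{Green function and Q-curvature integral}\label{sec:green}

For a smooth function $h$ on a four-manifold, set
\begin{gather*}
P=|\nabla h|^2,\qquad\Sigma=\nabla^2h+2dh\otimes dh-Pg,\qquad\varphi=\tr\Sigma=\Delta h-2P,\\
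T=Jg-A,\qquad\cF=(P+\varphi)\nabla h+T(\nabla h)-\Sigma(\nabla h).
\end{gather*}
Note that $\Sigma$ is the Hessian of $h$ in the metric $e^{-2h}g$, and that
\begin{equation}\label{gradP}
\Sigma(\nabla h)=\tfrac12\nabla P+P\nabla h .
\end{equation}
The point of the next identity is that its right side is quadratic.

\begin{lemma}\label{lem:identity}
We have $\Div\cF=\varphi^2+\langle T,\Sigma\rangle-|\Sigma|^2$.
\end{lemma}

\begin{proof}
We have $|\nabla^2h|^2=|\Sigma|^2-4\Sigma(\nabla h,\nabla h)+2P\varphi+4P^2$. Together with \eqref{gradP}, Bochner's formula becomes
$$\tfrac12\Delta P=|\Sigma|^2-\varphi^2+\Div(\varphi\nabla h)+\Ric(\nabla h,\nabla h).$$
The contracted Bianchi identity says that $\Div T=0$, whence
$$\Div\big(T(\nabla h)\big)=\langle T,\nabla^2h\rangle=\langle T,\Sigma\rangle+\Ric(\nabla h,\nabla h).$$
Since $\cF=-\frac12\nabla P+\varphi\nabla h+T(\nabla h)$, the result follows.
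\end{proof}

From now on $(M,g)$, $H$, $\Lambda$, $x_0$ and $r$ are as in Theorem \ref{thm:general}. Suppose that $u>0$ solves $\Delta u=(H+V)u$ on an open set, for some smooth $V$. In this section we take
$$h=-\tfrac12\log u,\qquad\hS=\Sigma+\tfrac12A,\qquad W=P+\tfrac14H .$$
Then $2\hS$ is the Schouten tensor of $u^2g$, and
$$\varphi=-\tfrac12(H+V),\qquad\tr\hS=\tfrac12(J-H-V),\qquad\Delta h=4P-2W-\tfrac12V .$$
Expanding the squares and using Lemma \ref{lem:identity}, we find
$$|\hS|^2-(\tr\hS)^2=-\Div\cF+\tfrac14(|A|^2-J^2)=-\Div\cF-\tfrac18(Q_H+\Delta H).$$
Substituting $A=2\hS-2\Sigma$ in $\cF$ and using \eqref{gradP}, we arrive at
\begin{equation}\label{Qidentity}
|\hS|^2-(\tr\hS)^2+\frac{Q_H}8=\Div\Big(2\hS(\nabla h)-\frac{\nabla W}2-\Big(2W+J-H-\frac V2\Big)\nabla h\Big).
\end{equation}

Fix a point $o\neq x_0$.

\begin{prop}\label{prop:green}
For some $c\geq0$ there is a positive solution $u$ of $-\Delta u+Hu=c\delta_o$ on $M$ with the following properties, where $X=M\setminus\{o\}$ if $c>0$ and $X=M$ if $c=0$.
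\begin{enumerate}
\item The measure $\mu=(|\hS|^2+(J-H)^2+|Q_H|)\ud v_g$ satisfies $\mu(X)\lesssim\Lambda$.
\item There are cutoffs $\chi$ on $X$, equal to one on any given compact subset of $X$, with $\int|\nabla\chi|^4\ud v_g$ arbitrarily small.
\item There are cutoffs $\chi$ on $M$, equal to one on any given compact subset of $M$, with $\int u^2|\nabla\chi|^2\ud v_g$ arbitrarily small.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Approximate Green functions.} Take a smooth function $d'$ with $|d'-d_g(o,\cdot)|\leq1$ and $|\nabla d'|\leq2$, and regular values $r_j\uparrow\infty$. Let $\eta=r_j-d'$ and $V=400\eta^{-2}$. Let $u_j$ be the minimal Green function of $-\Delta+H+V$ with pole $o$ on the component $M_j$ of $\{\eta>0\}$ containing $o$. The functions $u_j$ increase with $j$.

Near $\partial M_j$ the function $\eta^{10}$ is a supersolution. Hence $u_j=O(\eta^{10})$ there, and scaled interior estimates give $|\nabla^k\log u_j|=O(\eta^{-k})$. For this reason $\partial M_j$ contributes nothing to the integrations by parts below.

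We claim that
\begin{equation}\label{Vsmall}
\int_{M_j}\min\{1,u_j\}^{5/4}V^2\to0\quad\text{as }j\to\infty .
\end{equation}
In proving this, $C$ may depend on $g$, $H$ and $o$. Fix a small ball $B_0$ about $o$, and let $N_j=1+\max_{\partial B_0}u_j$. Since $\int Vu_j\leq1$, Harnack's inequality gives $N_j\leq Cr_j^2$. Moreover $u_j<N_j$ outside $B_0$, and $\int_{B_0}|\nabla u_j|\leq CN_j$. Test the equation with $\min\{u_j,N_j\}^{1/4}\eta^{-2}$. On $\{u_j<N_j\}$, use
$$4u_j^{1/4}|\nabla u_j|\eta^{-3}\leq\tfrac14u_j^{-3/4}|\nabla u_j|^2\eta^{-2}+16u_j^{5/4}\eta^{-4}.$$
We obtain
$$384\int_{M_j}\min\{u_j,N_j\}^{5/4}\eta^{-4}\leq CN_j^{1/4}r_j^{-2}+CN_j^{5/4}r_j^{-3}\leq Cr_j^{-1/2},$$
which proves \eqref{Vsmall}.

\emph{Step 2: A weighted estimate.} For $t\in\mr$ let $\psi(h)=(1+e^{h-t})^{-5/2}$ and $\lambda=-\psi'/\psi$. Then $0<\lambda<\frac52$ and $\psi''=(\frac75\lambda^2-\lambda)\psi$. Multiply \eqref{Qidentity} for $u_j$ by $\psi(h)$ and integrate by parts, twice for the term $\Delta W$.

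Near the pole, $h=\log d+\mathrm{const}+O(d)$ with the corresponding derivative bounds, where $d=d_g(o,\cdot)$. So the vector field in \eqref{Qidentity} is asymptotic to $-d^{-3}\nabla d$, and the pole contributes $2\pi^2$. The result is
\begin{multline*}
\int\psi\Big(|\hS|^2+\frac{Q_H}8+\lambda W^2+\Big(\frac{7\lambda^2}{10}-\frac\lambda2\Big)WP-2\lambda\hS(\nabla h,\nabla h)\Big)\\
=2\pi^2+\int\psi\Big((\tr\hS)^2-\frac\lambda4WV-\lambda\Big(J-H-\frac V2\Big)P\Big).
\end{multline*}
Since $H\geq0$, we have $P\leq W$, and therefore
$$\lambda W^2+\Big(\frac{7\lambda^2}{10}-\frac\lambda2\Big)WP\geq\frac\lambda4W^2+\frac45\lambda^2P^2 .$$
The trace-free part of $\hS$ contributes at most
$$\sqrt3\lambda|\hS|P\leq\frac45\lambda^2P^2+\frac{15}{16}|\hS|^2$$
to $2\lambda\hS(\nabla h,\nabla h)$. Estimating the remaining terms by Young's inequality, we get
\begin{equation}\label{weighted}
\int_{M_j}\psi\big(|\hS|^2+Q_H^++\lambda W^2\big)\lesssim\Lambda+\int_{M_j}\psi V^2 .
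\end{equation}
As $\psi\leq\min\{1,e^{2t}u_j\}^{5/4}$, the last integral tends to zero for each fixed $t$.

\emph{Step 3: Passing to the limit.} A subsequence of $u_j/u_j(x_0)$ converges smoothly away from $o$ to a solution $u$, with $c=\lim1/u_j(x_0)$. On a given compact set, the functions $h_j=-\frac12\log u_j$ are at most some $t$ for all large $j$, and so $\psi\geq2^{-5/2}$ there. Multiplying $u_j$ by a constant does not change $\hS$. Thus \eqref{weighted} gives (1).

Applying \eqref{weighted} with $t,t+1,\dots,t+n-1$, we see that $\chi=(1-(h_j-t)^+/n)^+$ satisfies $\int|\nabla\chi|^4\lesssim\Lambda n^{-3}$ for large $j$. If $c>0$, we multiply it by a logarithmic cutoff vanishing near $o$. This gives (2).

Finally, $\xi=u_j/(u_j(x_0)u)$ satisfies $\Div(u^2\nabla\xi)\geq0$ away from $o$, vanishes on $\partial M_j$, and tends to one smoothly on compact subsets of $M\setminus\{o\}$. Hence
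$$\int_{M_j\setminus B_0}u^2|\nabla\xi|^2\leq\int_{\partial B_0}u^2\xi|\nabla\xi|\to0 .$$
For (3), take $\chi=\min\{1,(4\xi-1)^+\}$ outside $B_0$ and $\chi=1$ on $B_0$.
\end{proof}

\section{The regularity scale}\label{sec:scale}

From here on, all operators, norms, balls and integrals refer to the metric $\hat g=u^2g$ on $X$, unless another metric or measure is shown. This metric is in general incomplete. Write $\mu=m\ud v_{\hat g}$, and set
$$v=u^{-1},\qquad U=\log v,\qquad Y=|\nabla U|^2+Hv^2=4u^{-2}W .$$
Then $g=v^2\hat g$ and $|\Ric|^2\lesssim m$. Using $\Delta\phi=u^{-4}\Div_g(u^2\nabla_g\phi)$, and \eqref{Qidentity} with $V=0$, we obtain
\begin{gather}
-\Delta U=Y\geq|\nabla U|^2,\qquad-\Delta v\geq0,\label{Ueq}\\
-\Delta Y=f_0+\Div Z,\qquad\text{where }|f_0|\lesssim m\text{ and }|Z|^2\lesssim mY .\label{Yeq}
\end{gather}

Choose $s_0>0$ so small that $s_0v(x_0)\leq r$ and $B(x_0,100s_0)$ is nearly Euclidean. Add to $m$ a smooth non-negative function of integral one supported in $B(x_0,s_0)$. We keep the notation $m$ and $\mu$. The preceding estimates remain true, and $\mu(X)\lesssim\Lambda$.

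Let $\eps>0$ be a small universal constant. It will be restricted in Lemmas \ref{lem:factor} and \ref{lem:neck}, and we take it small enough for Proposition \ref{prop:regular} to apply below. \emph{Implicit constants are independent of $\eps$, except in estimates with $\Lambda$ on the right side.}

Let $\rho(x)$ be the supremum of all $t$ such that $\bar B(x,t)$ is compact and different from $X$, and
\begin{equation}\label{small}
s^4\fint_{B(y,s)}m\leq\eps\quad\text{whenever }d(x,y)+s\leq t .
\end{equation}
The function $\rho$ is positive and $1$-Lipschitz, and $\rho(x_0)\leq s_0$. If $c>0$, then $\hat g$ is asymptotically Euclidean in suitably scaled inverted normal coordinates $y$ at $o$, and $m=O(|y|^{-6})$. Hence
\begin{equation}\label{rhoend}
\rho(y)\geq|y|/4\quad\text{for large }|y| .
\end{equation}

Consider the continuous metric $g_*=\rho^{-2}\hat g$, with distance $d_*$, balls $B^*(x,t)$ and measure $\nu=\rho^{-4}dv_{\hat g}$. Put
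$$\theta(x)=\nu(B^*(x,1)).$$
The function $\log\rho$ is $1$-Lipschitz for $d_*$, and it follows that $d_*$ is complete. By Proposition \ref{prop:regular}, (F1)--(F3) hold with universal constants on $\hat g$-balls $B(y,s)$ with $s\leq10^{-4}\rho(y)$. Consequently $(X,d_*,\nu)$ satisfies the doubling and Poincar\'e inequalities on balls of radius at most $t$, with constants depending only on $t$.

Call $x$ \emph{terminal} if $\rho>\rho(x)/2$ on $B(x,2\rho(x))$. If $x$ is not terminal, follow a curve of length less than $2\rho(x)$ until $\rho$ first equals $\rho(x)/2$. This gives a \emph{successor} $x'$ with
$$\rho(x')=\rho(x)/2,\qquad d_*(x,x')\leq4 .$$

\begin{lemma}\label{lem:terminal}
The set of points within $d_*$-distance $t$ of a terminal point has $\nu$-measure at most $C(t)\Lambda/\eps$.
\end{lemma}

\begin{proof}
Let $x$ be terminal. The ball $\bar B(x,\frac32\rho(x))$ lies in $B^*(x,4)$, so it is compact. If it were all of $X$, then $\rho(x)<2\rho(x_0)\leq2s_0$ and $X$ would have diameter at most $6s_0$, which is false. Therefore \eqref{small} fails for a ball $B(y,s)$ with $d(x,y)+s\leq\frac32\rho(x)$. Necessarily $s\geq\rho(y)>\rho(x)/2$. By doubling, $\eps\theta(x)\lesssim\mu(B^*(x,4))$. Now sum over a maximal set of terminal points that is $1$-separated for $d_*$.
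\end{proof}

The size of $B^*(x,1)$ in the original metric is measured by
$$\omega(x)=\rho(x)\exp\Big(\fint_{B^*(x,1)}U\ud\nu\Big).$$
The following estimate is in the spirit of Brezis-Merle \cite{BM}.

\begin{lemma}\label{lem:factor}
For $s\leq10^{-4}\rho(y)$ we have $\fint_{B(y,s)}Y\lesssim s^{-2}$. If $\eps$ is small, then on $B^*(x,t)$, with constants depending on $t$,
$$\omega\approx\omega(x),\qquad\rho v\gtrsim\omega(x),\qquad\fint_{B^*(x,t)}\Big(\Big(\frac{\rho v}{\omega(x)}\Big)^{16}+(\rho^2Y)^{8/5}\Big)\ud\nu\lesssim1 .$$
\end{lemma}

\begin{proof}
Testing \eqref{Ueq} with $\phi^2$ gives
\begin{equation}\label{form}
\int Y\phi^2\leq4\int|\nabla\phi|^2
\end{equation}
for compactly supported $\phi$. This proves the first assertion. By the Poincar\'e inequality, it also shows that the averages of $U$ over nearby balls of comparable size differ by $O(1)$. In particular $\omega\approx\omega(x)$.

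Fix $s\leq10^{-4}\rho(y)$, rescale so that $s=1$, and write $B_t=B(y,t)$. Test \eqref{Yeq} with $\chi^2(1+Y)^{-1/9}$, where $\chi$ is a cutoff in $B_4$ equal to one on $B_3$. Since $|Z|^2\lesssim mY$, we get
$$\int_{B_3}\frac{|\nabla Y|^2}{(1+Y)^{10/9}}\lesssim\int_{B_4}\big(m+(1+Y)^{8/9}\big)\lesssim|B_1| .$$
The Sobolev inequality for $(1+Y)^{4/9}$, followed by the Cauchy-Schwarz inequality, gives
\begin{equation}\label{Yhigher}
\fint_{B_3}\big(Y^{8/5}+|\nabla Y|\big)\lesssim1 .
\end{equation}

Next let $0<\lambda\leq1/10$. Choose a smooth $G\geq0$, supported in $B_{2\lambda}$, which attains its maximum $|B_1|/|B_\lambda|$ on all of $B_\lambda$. Solve $-\Delta\phi=G$ in $B_{10}$ with zero boundary values. By (F3), we have $\phi\leq C(\lambda)$ everywhere and $\phi\lesssim1$ outside $B_{1/2}$. Apply Lemma \ref{lem:hessian} to $\phi$, and then \eqref{form} to $|\nabla\phi|$ times a cutoff. This yields
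$$\int_{B_2}Y|\nabla\phi|^2\leq C(\lambda)|B_1|,\qquad\int_{B_2\setminus B_1}Y|\nabla\phi|^2\lesssim|B_1| .$$
For a cutoff $\chi$ in $B_2$ equal to one on $B_1$,
$$\int\chi YG=\int\big(f_0\chi\phi-Z\cdot\nabla(\chi\phi)\big)+\int(Y\nabla\phi-\phi\nabla Y)\cdot\nabla\chi .$$
Using \eqref{small} and \eqref{Yhigher}, we conclude that
$$\lambda^2\fint_{B_\lambda}|\nabla U|^2\leq\lambda^2\fint_{B_\lambda}Y\leq C\lambda^2+C(\lambda)\sqrt\eps .$$
Choose first $\lambda$ and then $\eps$. In the original scaling, the mean oscillation of $U$ is then as small as we please on all balls $B(y,t)$ with $t\leq10^{-4}\lambda\rho(y)$. The John-Nirenberg inequality and a covering argument give the bound for $v^{16}$. The lower bound for $v$ follows from (F2), because $v$ is superharmonic.
\end{proof}

Let $\mathcal T$ be the union of the balls $B^*(x,5)$ over all terminal points $x$. For a constant $0<c_0<1$, put
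$$\mathcal A=\mathcal T\cup\{\rho^2Y>c_0\}.$$
Call $x$ a \emph{source point} if $\nu(\mathcal A\cap B^*(x,5))\geq c_0\nu(B^*(x,5))$. Terminal points are source points. The next lemma uses the completeness of $g$.

\begin{lemma}\label{lem:source}
There is a universal $c_0$ such that, starting from any point and passing to successors, one reaches a source point in finitely many steps.
\end{lemma}

\begin{proof}
Otherwise there is an infinite sequence of successors $y_j$, none of which is a source point. Since $\fint_{B^*(y_j,5)}\rho^2Y\ud\nu\lesssim1$, H\"older's inequality gives
$$\fint_{B^*(y_j,5)}(\rho|\nabla U|)^{3/2}\ud\nu\lesssim c_0^{3/4}+c_0^{1/4}.$$
For small $c_0$, the averages of $U$ over $B^*(y_j,1)$ and $B^*(y_{j+1},1)$ thus differ by at most $\log\frac32$. Hence $\omega(y_{j+1})\leq\frac34\omega(y_j)$.

The $g_*$-gradient of $d_g(x_0,\cdot)$ has length at most $\rho v$. By Lemma \ref{lem:factor} and the Poincar\'e inequality, the averages of $d_g(x_0,\cdot)$ over the same two balls differ by $O(\omega(y_j))$. So these averages are bounded. As $g$ is complete, all the balls $B^*(y_j,1)$ meet a fixed compact subset of $M$. On its intersection with $X$, the function $\rho$ is bounded below, by \eqref{rhoend}. This contradicts $\rho(y_j)\to0$.
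\end{proof}

\section{An almost cylindrical conformal metric}\label{sec:cylinder}

For a smooth function $z>0$ on $X$, we now put $h=-\frac12\log z$. The quantities $P$, $\Sigma$, $\varphi$, $T$ and $\cF$ are defined as in Section \ref{sec:green}, with this $h$ and with the metric $\hat g$. Set $q=P/z$. Then
\begin{equation}\label{zidentities}
-\Delta z=2\Div(z\nabla h)=2z\varphi,\qquad z\nabla q=2\Sigma(\nabla h).
\end{equation}

\begin{prop}\label{prop:z}
For every compact set $\cK\subset X$ there is a smooth $z>0$ on $X$ such that
$$z\lesssim\rho^{-2}\ \text{ and }\ |\varphi|\lesssim\rho^{-2}\ \text{ on }X,\qquad z\gtrsim\rho^{-2}\ \text{ on }\cK,\qquad\int_X|\Sigma|^2\lesssim\Lambda .$$
The constants do not depend on $\cK$.
\end{prop}

Cover $\cK$ by finitely many unit balls of $g_*$, and follow the successors of their centers to source points $x_1,\dots,x_l$. Choose smooth functions $b$ and $e$ with
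$$\frac{c_0}4\leq\rho^2b\leq\frac{c_0}2,\qquad0\leq\rho^2e\leq1,\qquad\fint_{B^*(x_i,5)}\rho^2e\ud\nu\geq\frac{c_0}2\quad(1\leq i\leq l),$$
where $e$ has compact support in $\mathcal A\cap\bigcup_iB^*(x_i,5)$. Let $\beta$ be smooth and non-increasing, with $\beta=1$ on $[0,\frac12]$ and $\beta=0$ on $[1,\infty)$.

Let $a_0$, $a$ and $L$ be large universal constants, to be chosen in this order. Take a smooth non-decreasing function $F$ which vanishes on $[0,2]$, is constant on $[L+1,\infty)$, and satisfies
$$a(\min\{q,L\}-3)\leq F(q)\leq a(q-1)^+ .$$
We shall solve
\begin{equation}\label{zeq}
-\frac{\Delta z}{2z}=\varphi=zF(q)+V-S,\qquad V=a_0e\,\beta(z/b),\qquad S=z\,\beta(q)\beta(Y/z).
\end{equation}
The term $V$ raises $z$ to the size $\rho^{-2}$ at the source points. The term $F$ keeps $z$ from decaying too fast, and $S$ keeps it from decaying too slowly.

\begin{lemma}\label{lem:pointwise}
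For suitable $a_0$, $a$ and $L$, equation \eqref{zeq} has a bounded smooth positive solution on $X$ which satisfies the pointwise bounds of Proposition \ref{prop:z}, as well as $V\lesssim z$.
\end{lemma}

\begin{proof}
Suppose first that $X$ is non-compact, and let $\Omega$ run through a smooth exhaustion. A large constant, independent of $\Omega$, is a supersolution. Since $S\leq z$, the solution of $\Delta z_-=2z_-$ with $z_-=1$ on $\partial\Omega$ is a positive subsolution. If $X$ is compact, take $\Omega=X$, and let $z_-$ be a small multiple of the first eigenfunction of $-\Delta-2a_0e$, whose eigenvalue is negative. Between these barriers the nonlinearity is smooth and bounded. So there is a solution on $\Omega$ by the method of sub- and supersolutions \cite{AC}.

We prove the bounds at points far from $\partial\Omega$ in the distance $d_*$. Interior estimates then allow us to pass to the limit.

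\emph{The upper bound.} In this part the constants depend on $a_0$ and $a$, but not on $L$. The function $w=z^{1+a/2}$ satisfies $\Delta w=(2+a)(aP-\varphi)w$. We have $aP-zF\geq az\min\{q,1\}$, and $S=z$ wherever $q\leq\frac12$ and $Y\leq z/2$. Therefore
\begin{equation}\label{subsolution}
\Delta w\geq(2+a)\big(\tfrac12z\mathbf 1_{\{Y\leq z/2\}}-a_0\rho^{-2}\big)w .
\end{equation}
Given $x$, let $t=10^{-4}\rho(x)$. Let $y$ maximize $(t-d(x,y))^2z(y)$ on $\bar B(x,t)$, and put $s=(t-d(x,y))/2$. Then $z\leq4z(y)$ on $B(y,s)$. By (F2), $z\gtrsim z(y)$ on a definite fraction of $B(y,s/2)$.

Suppose that $s^2z(y)$ is large. Since $\fint_{B(y,s)}Y\lesssim s^{-2}$, we then have $Y\leq z/2$ on at least half of that fraction. On the other hand, Caccioppoli's inequality for \eqref{subsolution} gives
$$\fint_{B(y,s/2)}w^2z\mathbf 1_{\{Y\leq z/2\}}\lesssim s^{-2}w(y)^2 .$$
Hence $s^2z(y)\lesssim1$, and so $\zeta:=\rho^2z\lesssim1$ at $x$.

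Now $\Delta z\leq2z^2\lesssim\rho^{-2}z$. Applying (F2) to the supersolution $z$ and to the subsolution $w$, we obtain a Harnack inequality for $z$. Set
$$\bar\zeta(x)=\rho(x)^2\exp\Big(\fint_{B^*(x,1)}\log z\ud\nu\Big).$$
There is thus a constant $C_a\geq1$, independent of $L$, such that on $B^*(x,10)$ both $\zeta$ and $\bar\zeta$ lie within a factor $C_a$ of $\bar\zeta(x)$.

\emph{The lower bound.} Testing $\Delta h=2P+\varphi$ with the square of a cutoff gives
\begin{equation}\label{cacc}
\fint_{B^*(x,5)}\rho^2(P+zF+V)\ud\nu\lesssim1+\sup_{B^*(x,10)}\zeta,
\end{equation}
with a constant independent of $a_0$, $a$ and $L$. If $\zeta\leq c_0/8$ on $B^*(x_i,10)$, then $V=a_0e$ there, and \eqref{cacc} gives $a_0c_0\lesssim1$. Fix $a_0$ so large that this is impossible. Then
$$\bar\zeta(x_i)\geq\zeta_0:=\frac{c_0}{8aC_a}.$$
Take $L=aC_a^2/\zeta_0$.

Suppose that a point $x$ and its successor satisfy $\bar\zeta(x')\geq\zeta_0>\bar\zeta(x)$. Then $a/L\leq\zeta\leq1/a$ on $B^*(x,10)$, and so $\rho^2zF\geq a\min\{\rho^2P,a\}-3$ there. By \eqref{cacc}, the averages over $B^*(x,5)$ satisfy
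$$\fint\min\{\rho^2P,a\}\ud\nu\lesssim\frac1a,\qquad\fint\rho^2P\ud\nu\lesssim1,\qquad\text{hence}\qquad\fint(\rho^2P)^{3/4}\ud\nu\lesssim a^{-1/4}.$$
Fix $a$ large. By the Poincar\'e inequality, the averages of $\log z$ over $B^*(x,1)$ and $B^*(x',1)$ then differ by at most $\log2$. Since $\rho(x)=2\rho(x')$, we get $\bar\zeta(x)\geq2\bar\zeta(x')$, a contradiction.

So the bound $\bar\zeta\geq\zeta_0$ propagates back along each chain of successors. It follows that $z\gtrsim\rho^{-2}$ on $\cK$ and on the support of $e$. In particular $V\lesssim z$. Since $F$ is bounded, we also have $|\varphi|\lesssim\rho^{-2}$.
\end{proof}

The source points may be very numerous, since they can fill a long neck. To bound their total effect, we compare $z$ with the almost superharmonic function $Y$.

\begin{lemma}\label{lem:V}
We have $\int_X(zV+V^2)\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Since $V\lesssim z\lesssim\rho^{-2}$, the integral over $\mathcal T$ is controlled by Lemma \ref{lem:terminal}. At a point outside $\mathcal T$ where $V\neq0$, we have $z<b$ and $\rho^2Y>c_0$, and so $Y>2z$. It therefore suffices to bound $\int_{\{Y\geq2z\}}zV$. We may assume $Y\not\equiv0$.

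Take a smooth concave function $\Gamma$ with $\Gamma(t)=t$ for $t\leq1$ and $\Gamma(t)=\frac32$ for $t\geq2$. Put $t=Y/z$ and $\Phi=z\Gamma(t)$, so that $0\leq\Phi\leq\min\{Y,\frac32z\}$. By \eqref{Yeq} and \eqref{zidentities},
$$-\Delta\Phi=2(\Gamma-t\Gamma')z\varphi+\Gamma'f_0+\Div(\Gamma'Z)+|\Gamma''|\big(z|\nabla t|^2+Z\cdot\nabla t\big).$$
The factor $\Gamma-t\Gamma'$ is non-negative and vanishes for $t\leq1$, while $S=0$ for $t\geq1$. Also $Y\leq2z$ on the support of $\Gamma'$. Writing $Z'=\Gamma'Z$, we get
\begin{equation}\label{Phi}
-\Delta\Phi-\Div Z'\geq3zV\mathbf 1_{\{Y\geq2z\}}-Cm,\qquad|Z'|^2\lesssim m\Phi .
\end{equation}

Let $\chi_1$ be a cutoff from Proposition \ref{prop:green}(3), equal to one near $o$. If $c>0$, let $\chi_2$ be a standard smooth function which vanishes on $B^g(o,\delta)$ and equals one outside $B^g(o,2\delta)$. If $c=0$, let $\chi_2=1$. Put $N=\sup\Phi$, and test \eqref{Phi} with $(\chi_1\chi_2)^2e^{-\Phi/N}$.

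Differentiating the exponential produces the term $-N^{-1}(\chi_1\chi_2)^2e^{-\Phi/N}|\nabla\Phi|^2$, which absorbs the products of $\nabla\Phi$ with $Z'$ and with $\nabla\chi_1$. In the product of $\nabla\Phi$ with $\nabla\chi_2^2$ we integrate by parts, using $0\leq N(1-e^{-\Phi/N})\leq Y$. Since $e^{-1}\leq e^{-\Phi/N}\leq1$, we obtain
$$\int_{\{Y\geq2z\}}(\chi_1\chi_2)^2zV\lesssim\mu(X)+N\int|\nabla\chi_1|^2+\int Y\big(|\Delta\chi_2^2|+|\nabla\chi_2|^2\big).$$
The second term on the right is arbitrarily small. Near $o$ we have $Y=4u^{-2}W$ with $W\sim d_g(o,\cdot)^{-2}$. Hence, as $\delta\to0$, the upper limit of the last term is bounded by a universal constant.
\end{proof}

\begin{lemma}\label{lem:F}
We have $\int_Xz^2F(q)\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Let $\psi=\psi_0e^F$, where $\psi_0(q)$ is smooth and non-decreasing, with $\psi_0=0$ on $[0,1]$ and $\psi_0=1$ on $[2,\infty)$. For $0<\sigma\leq\frac12$, define $\xi$ and $\Theta$ by
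$$\xi(0)=0,\qquad\xi'=(q+F)\psi'+\sigma\psi,\qquad\Theta=(q+F)\psi-\xi .$$
Then $(\xi-\psi F)'=q\psi'-\psi F'+\sigma\psi\geq0$ and $\xi(2)\geq1$, so
\begin{equation}\label{gain}
\xi-\psi F\geq1\quad\text{on the support of }F .
\end{equation}
Also $\Theta'=(1+F'-\sigma)\psi$. As $\psi$ is non-decreasing, Lipschitz and eventually constant, this gives
\begin{equation}\label{Theta}
q\psi^2\lesssim\Theta\lesssim q .
\end{equation}

Consider the vector field $\mathcal G=\psi(q)\cF-\xi(q)z\nabla h$. It is supported in $\{q\geq1\}$, where $S=0$. With $T_1=T+V\hat g$, it equals
$$\mathcal G=\Theta z\nabla h+\psi\,T_1(\nabla h)-\psi\,\Sigma(\nabla h).$$
We compute its weighted divergence by Lemma \ref{lem:identity} and \eqref{zidentities}. The terms containing $z\nabla q\cdot\nabla h$ cancel by the choice of $\xi$, and there remains
\begin{align*}
z^{-\sigma}\Div(z^\sigma\mathcal G)={}&\psi\varphi^2-\xi z\varphi+\psi\big(\langle T,\Sigma\rangle-|\Sigma|^2\big)+\psi'\big(T_1(\nabla h,\nabla q)-\tfrac12z|\nabla q|^2\big)\\
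&-2\sigma\Theta zP-2\sigma\psi\,T_1(\nabla h,\nabla h).
\end{align*}
By \eqref{gain}, the sum of the first two terms is at most $-z^2F+C(zV+V^2)$. The term with $\psi'$ is at most $\frac12q\psi'|T_1|^2$. By \eqref{Theta}, $\psi^2P^2\lesssim\Theta zP$. Therefore, with $E=|T|^2+zV+V^2$ and $C$ independent of $\sigma$,
$$z^{-\sigma}\Div(z^\sigma\mathcal G)\leq-z^2F-\tfrac12\psi|\Sigma|^2-\sigma\Theta zP+CE .$$
Again by \eqref{Theta},
$$|\mathcal G|\lesssim(\Theta zP)^{3/4}+(\psi|\Sigma|^2+E)^{1/2}(\Theta zP)^{1/4}.$$
Integrating against $z^\sigma\chi^4$ and using Young's inequality, we find
$$\int\chi^4z^{2+\sigma}F\leq C\int z^\sigma E+C(\sigma)\int z^\sigma|\nabla\chi|^4 .$$
The function $z$ is bounded, and $\int|\nabla\chi|^4$ is conformally invariant. So Proposition \ref{prop:green}(2) removes the last term. Now let $\sigma\to0$, and use $|T|^2\lesssim m$ and Lemma \ref{lem:V}.
\end{proof}

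\medskip
\noindent{\bf Proof of Proposition \ref{prop:z}:}

Only the bound for $\Sigma$ is left. Let $\chi=\chi_1\chi_2$ be as in the proof of Lemma \ref{lem:V}. Testing $-\Delta z=2z\varphi$ with $z^\sigma\chi^2$ gives
$$2\int\chi^2z^{1+\sigma}\varphi\geq-\frac1\sigma\int z^{1+\sigma}|\nabla\chi|^2 .$$
The right side can be made arbitrarily small, because $z$ is bounded and, if $c>0$, satisfies $z=O(|y|^{-2})$ near $o$ by \eqref{rhoend}. Letting $\sigma\to0$, we get $\int zS\leq\int(z^2F+zV)\lesssim\Lambda$. Since $F$ is bounded and $S\leq z$, it follows that $\int\varphi^2\lesssim\Lambda$.

The definition of $\cF$ shows that
\begin{equation}\label{Fbounds}
\big|\cF\cdot\nabla h-P^2\big|\leq\tfrac12P^2+C(|\Sigma|^2+|T|^2),\qquad|\cF|\lesssim(P+|\Sigma|+|T|)P^{1/2}.
\end{equation}
For small $\sigma$, Lemma \ref{lem:identity} therefore gives
$$z^{-\sigma}\Div(z^\sigma\cF)\leq-\tfrac14|\Sigma|^2-\sigma P^2+C(\varphi^2+|T|^2).$$
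Integrate against $z^\sigma\chi^4$, with $\chi$ from Proposition \ref{prop:green}(2), and argue as at the end of the proof of Lemma \ref{lem:F}. We obtain $\int|\Sigma|^2\lesssim\int(\varphi^2+|T|^2)\lesssim\Lambda$. \qed

\section{Necks and volume growth}\label{sec:necks}

Let $z$ be given by Proposition \ref{prop:z}, for a compact set $\cK$ to be chosen later. Set
$$k=z\hat g,\qquad\mathfrak d=(|\Sigma|^2+|\Ric_{\hat g}|^2)\ud v_{\hat g},$$
so that $\mathfrak d(X)\lesssim\Lambda$. On $\cK$ we have $k\approx g_*$ and $h=\log\rho+O(1)$. The conformal change formulas give
\begin{equation}\label{cylinder}
|\nabla h|_k^2=q,\qquad\nabla_k^2h=\Sigma,\qquad\Ric_k=2(qk-dh\otimes dh)+\Ric_{\hat g}+2\Sigma+\varphi\hat g .
\end{equation}
Thus $\mathfrak d$ measures how far $k$ is from a cylinder with axis $\nabla h$ and positively curved cross-section.

Since $|\Delta z|\lesssim\rho^{-2}z$, the H\"older estimate of (F2) applies to $z$. Lemma \ref{lem:hessian}, applied to a multiple of $z-z(y)$, then gives a universal $\alpha\in(0,1)$ with
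\begin{equation}\label{decay}
s^4\fint_{B(y,s)}(|\Sigma|^2+P^2)\lesssim\Big(\frac s{\rho(y)}\Big)^{\alpha}\quad\text{for }s\leq10^{-5}\rho(y).
\end{equation}

Given constants $K'$ and $\eta$, call $x$ \emph{regular} if $B^*(x,K')$ lies in $\cK$, contains no terminal point, and satisfies $\mathfrak d(B^*(x,K'))\leq\eta\theta(x)$. The next lemma is a Myers theorem for the cross-sections. Its proof uses weighted geodesics, as in Shen-Ye \cite{ShYe}.

\begin{lemma}\label{lem:neck}
There are universal constants $t_1$ and $C_1$ with the following property. For every $K\geq t_1$, one can choose $K'\geq K$ so that, if $\eta$ and $\eps$ are small enough, every regular point $x$ satisfies
\begin{enumerate}
\item $\theta(x)\leq C_1\int_{B^*(x,t_1)}P^2$;
\item $d_*(y_1,y_2)\leq C_1\big(1+|h(y_1)-h(y_2)|\big)$ for all $y_1,y_2\in B^*(x,K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass from $x$ to its successors. Since $h=\log\rho+O(1)$, after a universal number of steps the average of $h$ over the unit ball has dropped by at least one. For a universal $t_1$, the Poincar\'e inequality thus gives $\fint_{B^*(x,t_1)}q^{3/4}\ud\nu\gtrsim1$. This proves (1). The average of $q^2$ over the same ball is bounded by \eqref{decay}, so H\"older's inequality also gives
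$$\kappa:=\fint_{B^*(x,t_1)}\sqrt q\ud\nu\approx1 .$$

For (2) we work in the metric $k$. Choose $n\geq10$ and then $K'$, depending only on $K$, so that $B^*(x,K)\subset B^k(x,n/10)$ and $B^k(x,8n)\subset B^*(x,K')$. We have $B^*(x,K')\neq X$, since on a compact $X$ a minimum point of $\rho$ is terminal. By Proposition \ref{prop:regular}, (F1) and $k\approx g_*$, the ball $B^k(x,4n)$ is $D$-controlled for a universal $D$. Put
$$V_0=|\Sigma|_k+|\Ric_{\hat g}|_k+|\sqrt q-\kappa| .$$
Let $y\in B^k(x,4n)$ and let $s_1$ be small. By \eqref{decay} and \eqref{small},
$$s^4\fint_{B^k(y,s)}V_0^2\ud v_k\lesssim s_1^\alpha+\eps\quad\text{for }s\leq s_1 .$$
For $s_1\leq s\leq1$ the same quantity is at most $C(K',s_1)\eta$. Here we use the regularity of $x$, the inequality $|\nabla\sqrt q|_k\leq|\Sigma|_k$, and the Poincar\'e inequality.

Fix $\delta$ small in terms of $n$. For small $s_1$, $\eta$ and $\eps$, Lemma \ref{lem:weight} provides a weight $f$ for $V_0$ and $\delta$. The points $y_1,y_2$ are then joined inside $B^k(x,n/2)$ by a minimizing geodesic of $e^{2f}k$. Parametrize it by $k$-arclength $s\in[0,\ell]$, where $d_k(y_1,y_2)\leq\ell\leq n$. Its unit tangent $N$ satisfies $\nabla_NN=\nabla^\perp f$.

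Let $\mathrm{II}$ and $\mathfrak h$ be the second fundamental form and the mean curvature, in the metric $k$, of the distance spheres of $e^{2f}k$ about $y_1$. These spheres move with normal speed $e^{-f}$. So along the geodesic the function $\mathfrak b=\mathfrak h+\dot f$ satisfies
$$\dot{\mathfrak b}=-|\mathrm{II}|^2-\mathfrak h\dot f-\Ric_k(N,N)+\Delta_kf .$$
We have $|\mathrm{II}|^2\geq\frac13\mathfrak h^2$ and
$$\tfrac13\mathfrak h^2+\mathfrak h\dot f+\dot f^2-\tfrac14\mathfrak b^2=\tfrac1{12}(\mathfrak h+3\dot f)^2\geq0 .$$
By \eqref{cylinder} and Lemma \ref{lem:weight}, it follows that
$$\dot{\mathfrak b}+\frac{\mathfrak b^2}4\leq-2(q-\dot h^2)-\frac{V_0+|\nabla f|_k^2}{2\delta}.$$
For a cutoff $\chi$ on $(0,\ell)$, one has $\int\chi^2(\dot{\mathfrak b}+\mathfrak b^2/4)\geq-4\int\dot\chi^2$. We may assume $\ell\geq3+16\kappa^{-2}$, for otherwise (2) is clear. Letting $\chi$ approach $\min\{1,s,\ell-s\}$, we obtain
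$$\int_1^{\ell-1}(q-\dot h^2)\ud s\leq4,\qquad\int_1^{\ell-1}\big(V_0+|\nabla f|_k^2\big)\ud s\leq16\delta .$$

Both $\sqrt q-\kappa$ and its derivative are bounded by $V_0$, so $|\sqrt q-\kappa|\leq32\delta$ on $[1,\ell-1]$. Since $|\ddot h|\leq V_0+\sqrt q\,|\nabla f|_k$, the oscillation of $\dot h$ on this interval is $O(\sqrt{n\delta})$. At some point of the interval, $\dot h^2\geq q-\kappa^2/4$. For small $\delta$, the function $\dot h$ therefore keeps its sign and satisfies $|\dot h|\geq\kappa/2$ on $[1,\ell-1]$. On the two remaining unit intervals, $h$ changes by $O(1)$. Hence $|h(y_1)-h(y_2)|\geq\kappa\ell/2-C$ with $C$ universal, which proves (2).
\end{proof}

Take a maximal subset of $X$ which contains $x_0$ and is $1$-separated for $d_*$. We call its points \emph{vertices}, and two vertices are \emph{adjacent} if their $d_*$-distance is at most $3$. A ball $B^*(x,t)$ contains at most $C(t)$ vertices. On adjacent vertices in $\cK$, the values of $h$ differ by at most a universal constant $a_1$.

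\begin{lemma}\label{lem:paths}
For suitable universal $K$, $K'$, $\eta$ and $\eps$, the following hold for every path $y_0,\dots,y_n$ of successively adjacent vertices.
\begin{enumerate}
\item If all the $y_i$ are regular, then $\theta(y_n)\lesssim\theta(y_0)+\sum_i\mathfrak d(B^*(y_i,K))$.
\item If each $y_i$ is regular or adjacent to a regular vertex, and $|h(y_0)-h(y_n)|\leq a_1$, then $d_*(y_0,y_n)\leq C_2:=C_1(1+a_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a universal $a_2$ with $|h-h(x)|\leq a_2$ on $B^*(x,t_1)$ for regular $x$. Let $\vartheta$ be a smooth cutoff on $\mr$, equal to one on $[-a_2,a_2]$ and supported in $[-a_2-1,a_2+1]$. Put $C_3=C_1(3+a_1+a_2)$ and $K=t_1+2C_3+10$. By Lemma \ref{lem:neck}(2), the part of $B^*(x,K)$ where $|h-h(x)|\leq a_1+a_2+1$ lies in $B^*(x,C_3)$. Define the flux
$$\mathfrak f(x)=\int_{B^*(x,K)}\vartheta(h-h(x))\,\cF\cdot\nabla h .$$
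By \eqref{Fbounds}, \eqref{decay} and Lemma \ref{lem:neck}(1), we have $\mathfrak f(x)\approx\theta(x)$ if $\eta$ is small.

Let $y$ be regular and adjacent to $x$. By the remark on supports, the integral defining $\mathfrak f(y)$ may also be taken over $B^*(x,K)$. The function $\vartheta(t-h(x))-\vartheta(t-h(y))$ has integral zero, so it is the derivative of a compactly supported function $\Xi(t)$ with $|\Xi|\lesssim1$. Then $\Xi(h)$ has compact support in $B^*(x,K)$, and Lemma \ref{lem:identity} gives
$$|\mathfrak f(x)-\mathfrak f(y)|=\Big|\int_{B^*(x,K)}\Xi(h)\Div\cF\Big|\lesssim\mathfrak d(B^*(x,K)).$$
Summing along the path proves (1).

(2) By Lemma \ref{lem:neck}(2), it suffices to show that $d_*(y_0,y_n)<K-3$. This is clear for $n\leq1$, and we proceed by induction. Write $h_i=h(y_i)$, and assume $h_0\leq h_n$. The interval $I=[h_n-a_1,h_0+a_1]$ has length at least $a_1$, so the sequence $h_i$ cannot jump over it. Moreover $h_1$ does not lie above $I$, and $h_{n-1}$ does not lie below $I$. Hence $h_i\in I$ for some $0<i<n$. This value is within $a_1$ of both $h_0$ and $h_n$. The induction hypothesis gives $d_*(y_0,y_n)\leq2C_2<K-3$.
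\end{proof}

All constants, including $\eps$, are now fixed.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:general}:}

Let $\mathcal N$ be the set of vertices $x$ such that $B^*(x,1)$ meets $B^g(x_0,r)$. The main point is to prove
\begin{equation}\label{key}
\sum_{x\in\mathcal N}\omega(x)\theta(x)\lesssim\Lambda r .
\end{equation}

For $x\in\mathcal N$, there is a curve in $X$ of $g$-length less than $r$ from $x_0$ to $B^*(x,1)$. Mark points on it at unit intervals of $g_*$-length, and replace them by nearest vertices. By Lemma \ref{lem:factor}, each unit piece has $g$-length at least a constant times the value of $\omega$ on it. Also $\omega(x_0)\lesssim\rho(x_0)v(x_0)\leq r$. After erasing loops, we get a simple path of vertices $\gamma_x$ from $x_0$ to $x$ with
\begin{equation}\label{pathlength}
\sum_{y\in\gamma_x}\omega(y)\lesssim r .
\end{equation}

Fix a finite set $\mathcal E\subset\mathcal N$, and choose $\cK$ to contain the $K'$-neighborhoods, for $d_*$, of the paths $\gamma_x$ with $x\in\mathcal E$. Call a vertex of these paths \emph{exceptional} if it is $x_0$ or is not regular. Define
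$$\mathfrak e(y)=\mathfrak d(B^*(y,K))+\begin{cases}\theta(y)&\text{if $y$ is exceptional},\\0&\text{otherwise}.\end{cases}$$
We have $\theta(x_0)\lesssim1$ by the choice of $s_0$. Any other exceptional vertex $y$ is within distance $K'$ of a terminal point, or satisfies $\eta\theta(y)<\mathfrak d(B^*(y,K'))$. Lemma \ref{lem:terminal} and $\mathfrak d(X)\lesssim\Lambda$ therefore give $\sum_y\mathfrak e(y)\lesssim\Lambda$.

Let $\gamma_x'$ be the final segment of $\gamma_x$ which begins at its last exceptional vertex. By Lemma \ref{lem:paths}(1) and doubling, $\theta(x)\lesssim\sum_{y\in\gamma_x'}\mathfrak e(y)$. Setting $\mathcal E_y=\{x\in\mathcal E:y\in\gamma_x'\}$, we obtain
\begin{equation}\label{exchange}
\sum_{x\in\mathcal E}\omega(x)\theta(x)\lesssim\sum_y\mathfrak e(y)\sum_{x\in\mathcal E_y}\omega(x).
\end{equation}

We claim that each inner sum is $O(r)$. If $\mathcal E_y\subset\{y\}$, this follows from \eqref{pathlength}. Otherwise consider the segments of $\gamma_x$ from $y$ to $x$, for $x\in\mathcal E_y$. All their vertices other than $y$ are regular, so Lemma \ref{lem:paths}(2) applies to any two of these vertices. Let $x^+$ and $x^-$ be points of $\mathcal E_y$ where $h$ is largest and smallest, and let $\gamma$ be the union of their two segments. For each $x\in\mathcal E_y$, there is $\tilde x\in\gamma$ with $|h(x)-h(\tilde x)|\leq a_1$, and thus $d_*(x,\tilde x)\leq C_2$. So $\omega(x)\approx\omega(\tilde x)$, and the map $x\mapsto\tilde x$ has bounded multiplicity. The claim now follows from \eqref{pathlength}. Since $\mathcal E$ was arbitrary, \eqref{exchange} proves \eqref{key}.

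For $x\in\mathcal N$ we have $\omega(x)\lesssim r$. Using $Hv^2\leq Y$, H\"older's inequality and Lemma \ref{lem:factor}, we find
$$\int_{B^*(x,1)}(r^{-3}+H^{3/2})\ud v_g\leq\int_{B^*(x,1)}\big(r^{-3}(\rho v)^4+(\rho^2Y)^{3/2}\rho v\big)\ud\nu\lesssim\omega(x)\theta(x).$$
Write $H_r=r^{-2}+H$. By \eqref{key},
\begin{equation}\label{Hbound}
\int_{B^g(x_0,r)}H_r^{3/2}\ud v_g\lesssim\Lambda r\quad\text{for every }r>0 .
\end{equation}

It remains to estimate the Ricci tensor. We return to the metric $g$. The definition of $Q_H$ gives
$$2|A|^2\leq-\Delta_gH+4H^2+4(J-H)^2+Q_H^- .$$
Multiply by $\chi^2H_r^{-1/2}$, where $\chi$ is a cutoff in $B^g(x_0,2r)$ with $\chi=1$ on $B^g(x_0,r)$ and $|\nabla\chi|\leq2/r$. Integration by parts and Young's inequality show that
$$-\int\chi^2H_r^{-1/2}\Delta_gH\ud v_g\leq2\int|\nabla\chi|^2H_r^{1/2}\ud v_g .$$
With \eqref{Hbound} for the radius $2r$, we get
$$\int_{B^g(x_0,r)}|A|^2H_r^{-1/2}\ud v_g\lesssim\int_{B^g(x_0,2r)}H_r^{3/2}\ud v_g+\Lambda r\lesssim\Lambda r .$$
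Since $|\Ric_g|\lesssim|A|$ and $|A|^{3/2}\leq|A|^2H_r^{-1/2}+H_r^{3/2}$, the theorem follows. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:main}:}

Apply Theorem \ref{thm:general} with $H=J$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:infinity}:}

Choose a smooth $H\geq0$ which equals $J$ near infinity. Then $Q_H=Q_g$ near infinity, so $\Lambda$ is finite. Part (1) follows from Theorem \ref{thm:general} and H\"older's inequality. In part (2), we have $|\Ric_g|^{3/2}\gtrsim c^{3/2}r^{-3\alpha/2}$ on the part of $B^g(x_0,r)$ outside a fixed compact set. Theorem \ref{thm:general} then gives the stated growth. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:L2}:}

Take $H=0$ in Theorem \ref{thm:general}. Then $(J-H)^2+Q_H^-\leq J^2+2|A|^2\leq|\Ric_g|^2$. \qed

\begin{thebibliography}{99}
\bibitem{AC} H. Amann and M. G. Crandall, \emph{On some existence theorems for semi-linear elliptic equations}, Indiana Univ. Math. J. 27 (1978), 779--790.
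\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS Tracts in Mathematics 17, 2011.
\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991), 1223--1253.
\bibitem{Ca1} G. Carron, \emph{Geometric inequalities for manifolds with Ricci curvature in the Kato class}, arXiv:1612.03027.
\bibitem{Ca2} G. Carron, \emph{Euclidean volume growth for complete Riemannian manifolds}, arXiv:2003.04009.
\bibitem{CMT} G. Carron, I. Mondello and D. Tewodrose, \emph{Kato meets Bakry-\'Emery}, arXiv:2305.07428.
\bibitem{CQY} S.-Y. A. Chang, J. Qing and P. C. Yang, \emph{On the Chern-Gauss-Bonnet integral for conformal metrics on $\mr^4$}, Duke Math. J. 103 (2000), 523--544.
\bibitem{CQY2} S.-Y. A. Chang, J. Qing and P. C. Yang, \emph{Compactification of a class of conformally flat 4-manifold}, Invent. Math. 142 (2000), 65--93.
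\bibitem{Ch} H. Cheng, \emph{Unbounded normalized scalar curvature integrals in dimension four}, arXiv:2609.10323.
\bibitem{CV} S. Cohn-Vossen, \emph{K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen}, Compositio Math. 2 (1935), 69--133.
\bibitem{CR} R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.
\bibitem{Co} T. H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. 209 (2012), 229--263.
\bibitem{Fi} F. Fiala, \emph{Le probl\`eme des isop\'erim\`etres sur les surfaces ouvertes \`a courbure positive}, Comment. Math. Helv. 13 (1941), 293--346.
\bibitem{Ga} S. Gallot, \emph{Isoperimetric inequalities based on integral norms of Ricci curvature}, Ast\'erisque 157--158 (1988), 191--216.
\bibitem{Gu} M. J. Gursky, \emph{The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE}, Comm. Math. Phys. 207 (1999), 131--143.
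\bibitem{HK} P. Haj{\l}asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no. 688.
\bibitem{HY} F. Hang and P. C. Yang, \emph{Sign of Green's function of Paneitz operators and the Q curvature}, Int. Math. Res. Not. (2015), 9775--9791.
\bibitem{HZ} T. Hao and J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem{Ha} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964), 705--727.
\bibitem{He} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.
\bibitem{Hu} A. Huber, \emph{On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. 32 (1957), 13--72.
\bibitem{JLW} X. Jiang, M. Li and Z. Wang, \emph{Bonnet-Myers type theorems for Q-curvature on four-manifolds}, arXiv:2607.25343.
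\bibitem{Li24} M. Li, \emph{Conformal metrics with finite total Q-curvature revisited}, arXiv:2405.09872.
\bibitem{Li26} M. Li, \emph{Fundamental group and Q-curvature on open four-manifolds}, arXiv:2611.19234.
\bibitem{Ma} S. Ma, \emph{Cohn-Vossen theory for locally conformally flat manifolds}, arXiv:2606.13979.
\bibitem{PW} P. Petersen and G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. 7 (1997), 1031--1045.
\bibitem{Pe} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009), 255--265.
\bibitem{Qi} Z. Qian, \emph{Estimates for weighted volumes and applications}, Quart. J. Math. Oxford 48 (1997), 235--242.
\bibitem{vR} M.-K. von Renesse, \emph{On local Poincar\'e via transportation}, Math. Z. 259 (2008), 21--31.
\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, London Math. Soc. Lecture Note Series 289, 2002.
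\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Lectures on differential geometry}, International Press, 1994.
\bibitem{ShYe} Y. Shen and R. Ye, \emph{On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. 85 (1996), 109--116.
\bibitem{St} K.-T. Sturm, \emph{Ricci tensor for diffusion operators and curvature-dimension inequalities under conformal transformations and time changes}, J. Funct. Anal. 275 (2018), 793--829.
\bibitem{TV} G. Tian and J. Viaclovsky, \emph{Volume growth, curvature decay, and critical metrics}, Comment. Math. Helv. 83 (2008), 889--911.
\bibitem{Xu} G. Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\end{thebibliography}
\end{document}
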